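\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\O{{\mathcal O}}
\def\Diff{{\rm Diff}}
\def\pf{\noindent{\bf Proof.} }
\def\qed{$\square$\medskip}

\begin{document}
\title{On the scaling anomaly of the $G$-function and the variance of the spectrum for singularities in three variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The scaling anomaly of the $G$-function of an isolated singularity in three variables is shown to be non-negative. This is Hertling's conjecture on the variance of the spectrum, in the only dimension in which it was undecided. The anomaly is written in terms of local data on a minimal model and is then estimated by a sum over the double curves of the exceptional divisor.
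\end{abstract}

\section{Introduction}

An isolated singularity $f:(\C^n,0)\to(\C,0)$ with Milnor number $\mu$ has a spectrum $\alpha_1\le\dots\le\alpha_\mu$, contained in $(0,n)$ and symmetric about $n/2$. The base of its semiuniversal unfolding is a Frobenius manifold, and so carries an isomonodromic tau-function $\tau_I$ and a $G$-function $G=\log\tau_I-\frac1{24}\log J$, where $J$ is the Jacobian between flat and canonical coordinates \cite{DZ}. The derivative of $G$ along the Euler field is a constant, the scaling anomaly
\[
\gamma=\frac{\mu(\alpha_\mu-\alpha_1)}{48}-\frac14\sum_j\Big(\alpha_j-\frac n2\Big)^2 .
\]
Hertling \cite{H} showed that $\gamma=0$ for weighted homogeneous $f$, and conjectured in 2000 that $\gamma\ge0$ always.

For $n=2$ the conjecture was proved by M.~Saito for irreducible curves and by Br\'elivet \cite{Br} in general. For $n\ge4$ it is false, by recent examples of Becerra, Katzarkov and Lupercio \cite{BKL1} and of Ma (see \cite{BKL2}). For $n=3$ it has been verified in special classes, among them the singularities of modality at most three (Hertling; Shi, Wang and Zuo) and certain Yomdin singularities \cite[Theorem 3.1]{BKL2}. Both \cite{BKL1} and \cite{BKL2} leave the general case $n=3$ as an open question. That case is proved here.

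Our approach has a parallel in the work of Kokotov and Strachan \cite{KS} on Hurwitz spaces. There the factors of $\tau_I$ and $J$ which are hard to compute cancel, and $\gamma$ becomes a sum of elementary terms attached to the boundary. We likewise never compute the spectrum, and look for terms attached to a boundary, here the exceptional divisor of a minimal model. The formulae of \cite{KS} are not needed.

In section 2 the anomaly is calculated on a minimal model and the theorem is stated. In section 3 the exceptional divisors are contracted step by step, which bounds $\gamma$ below by a sum over double curves. In section 4 the terms of this sum are estimated. One kind of term can be negative, and it is compensated by another double curve.

\section{The scaling anomaly}

The second moment of the spectrum is expressed on a log resolution in \cite[Theorem 4.3]{BKL2}. The spectral genus and the Bernoulli sum of the monodromy used below appear in the work of Eriksson and Freixas i Montplet \cite{EF1,EF2}. To control signs we need a formula on a singular model, and we derive one from the start.

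\subsection{Preliminaries}

\subsubsection{Known results}

From now on $n=3$, $\alpha=\alpha_1$, and $f$ is a polynomial. Integrals $\int d\chi$ are taken with respect to the Euler characteristic. We use the minimal model program for dlt threefolds, together with adjunction, the negativity lemma and the connectedness theorem \cite{K,KM}. We also use A'Campo's formula \cite{AC} and the following three facts.

\begin{itemize}
\item[(A)] For $0<\theta<1$ the colength of the multiplier ideal of $f^\theta$ is the number of $\alpha_j\le\theta$ \cite{Bu}. In particular $\min(\alpha,1)$ is the log canonical threshold.
\item[(B)] The stringy Euler number of a sub-klt pair at a point is $\sum_I\chi(E_I^\circ)/\prod_{i\in I}t_i$. Here the $E_I^\circ$ are the parts over that point of the strata of a log resolution, and the $t_i$ are the log discrepancies. It does not depend on the resolution \cite{Ba}. For the crepant quotient, by a finite diagonal group $\Gamma$, of the coordinate hyperplanes with log discrepancies $t_i$, it equals $|\Gamma|/\prod t_i$.
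\item[(C)] Let $v$ be a divisorial valuation centred at $0\in\C^3$ with log discrepancy $A(v)$. The ideal $\{v\ge\lambda\}$ has colength at least $27\lambda^3/(6A(v)^3)$ \cite[Theorem 1.1]{dFEM}.
\end{itemize}

If $\alpha\ge1$ then $f$ is simple, simple elliptic or a cusp, and $\gamma\ge0$ by \cite[section 7]{H}. So we assume $\alpha<1$.

For a map $h$ with eigenvalues $e^{2\pi i\theta}$, $0\le\theta<1$, on cohomology, put
\[
\beta(h)=6\sum\pm\Big(\theta^2-\theta+\frac16\Big),
\]
the sign being given by the parity of the degree. An orbit of $j$ points contributes $1/j$. For an automorphism of a root lattice we add $1$, the contribution of $H^0$.

\subsubsection{Models and charts}

A {\it model} is a projective birational morphism $Y\to\C^3$, an isomorphism away from $0$, such that $Y$ is ${\mathbb Q}$-factorial and $(Y,E)$ is dlt. Here $E=\sum E_i$ is the reduced exceptional divisor. Let $N_i$ be the order of $f$ along $E_i$, let $\nu_i$ be the log discrepancy, and put $A_i=\nu_i/N_i\ge\alpha$. If $D$ is the strict transform of $f=0$, then
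\begin{equation}\label{lin}
K_Y+E\sim\sum\nu_iE_i,\qquad D\sim-\sum N_iE_i .
\end{equation}
Put $P_r=K_Y+E+rD$ and $Q=P_1$.

The {\it chart} at a point is the smallest abelian cover, \'etale in codimension one, on which the $E_i$ become Cartier. Its group acts faithfully on their equations. By (\ref{lin}) it is Gorenstein and $D$ is Cartier on it. Strata of dlt pairs are normal, so the chart at a point $p$ of a double curve is smooth, with normal crossings. Its group acts faithfully on the curve and is cyclic, of order $m_p$. At triple points $m_p=1$. The same holds for $E+D$ if this divisor is dlt.

A double curve $C\subset E_1\cap E_2$ of $E$ will be called an {\it edge}, and a triple point of $E$ a {\it corner}. Number the two components so that $A_1\ge A_2$ and put
\[
\Delta=\nu_1N_2-\nu_2N_1,\qquad g=\gcd(N_1,N_2),\qquad\sigma=\Delta/g,\qquad B=(N_1E_1+N_2E_2)/g .
\]
Suppose that $D$ contains no edge or corner, and let $a_p$ be the intersection multiplicity of $D$ and $C$ in the chart at $p$. By adjunction
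\begin{equation}\label{adj}
P_r|_C=K_C+({\rm corners})+\sum_p\Big(1-\frac{1-ra_p}{m_p}\Big)p .
\end{equation}

The $g$-th root of the leading coefficient of $f$ along $C$ defines a cyclic cover $\tilde C\to C$ of degree $g$, independent of the model. Let $c$ be its number of components and $g_p$ the number of points over $p$. Then $c\,|\,g_p$, and $g_p\,|\,a_p$ away from the corners. At a corner $g_p=\gcd(N_1,N_2,N_3)$. At any other point $p\notin D$ the Cartier index of $B$ is $g/g_p$, and the points over $p$ are orbifold points of order
\[
n_p=m_pg_p/g .
\]
The divisor $\nu_1E_1+\nu_2E_2$ has index $m_p$, and it is a multiple of $B$ if $\Delta=0$. Hence $n_p=1$ if $\Delta=0$.

\subsubsection{Du Val points}

Let $E_i^*$ be the part of $E_i$ lying on no other $E_j$, and let $y\in E_i^*$. The group of the chart is cyclic, of order $l_y$. The preimage $\{t=0\}$ of $E_i$ is Gorenstein and klt, so it is smooth or Du Val. The Milnor fibre of $\varphi=t^{l_y}$ at $y$ is a smoothing of it. Let $\Lambda_y$ be its root lattice and $h_y$ the monodromy of $\varphi$. Let $\iota_y$ be the diagram automorphism by which a generator of the group acts on the minimal resolution. Put
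\[
e_y=1+{\rm rk}\,\Lambda_y,\qquad s_y=\nu_i/l_y ,
\]
and let $S_y(s)$ be $s$ times the stringy Euler number of $(Y,E-s\,{\rm div}\,\varphi)$ at $y$. For all but finitely many $y$ one has $\Lambda_y=0$ and $S_y\equiv1$.

\begin{lemma}\label{weyl}
$S_y(\infty)=\beta(h_y)$, and $S_y(0)=\beta(\iota_y)=\max_w\beta(wh_y)$, where $w$ runs over the Weyl group of $\Lambda_y$.
\end{lemma}

\pf The first equality is A'Campo's formula. The number $l_yS_y(0)$ is the stringy Euler number of $(E_i,\Diff)$ at $y$. Computing it by (B) on the quotient of the minimal resolution gives $l_y\beta(\iota_y)$.

The maps $h_y$ and $\iota_y^{\pm1}$ act in the same way on the first homology of the link, which is $\Lambda_y^*/\Lambda_y$. The kernel of this action is the Weyl group. So it remains to show that $\beta(w\iota)\le\beta(\iota)$ for a diagram automorphism $\iota$. This is clear for $\iota=1$.

For types $A$ and $D$ with $\iota$ of order two, write $w\iota$ as a signed permutation. A cycle of length $j$ contributes $1/j$ or $-1/(2j)$ according to its sign. In type $A$ the sign is $(-1)^j$, and in type $D$ there is at least one negative cycle. In both cases $\iota$ gives the maximum.

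For $E_6$ and for triality, $\beta(\iota)-1$ is $3$ and $4/3$ respectively. Conjugate a general fixed vector of $w\iota$ into the dominant chamber. This shows that either $w\iota$ is conjugate to $\iota$, or its fixed space has dimension at most $3$, respectively $1$. An eigenvalue $-1$ contributes $-1/2$, and the non-real eigenvalues contribute on average at most $1/6$ each. This gives the bounds $17/6$ and $5/6$. \qed

\begin{lemma}\label{sb}
If $(E_i,\Diff)$ is toric at $y$, then $\iota_y=1$ and $s_y\ge1/e_y$. If $\Lambda_y$ has type $D$ or $E$, then $s_y\ge1/2$. If it has type $A$ and $\iota_y\ne1$, then $s_y\ge3/2$.
\end{lemma}

\pf In the first two cases there are eigenfunctions $u,u'$ such that $(t,u,u')$ is a finite map from the chart to $\C^3$, of degree $j=e_y$ or $j=2$. Extend to the chart the monomial valuation with weights $(1/\nu_i,1,1)$. Its restriction $v$ to the original $\C^3$ has $A(v)\le3$. Counting invariants on the chart, the colength of $\{v\ge\lambda\}$ is at most $js_y\lambda^3/6+o(\lambda^3)$. By (C), $js_y\ge1$.

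In the third case the chart is $u^2=u'^2+\psi(z,t)$ in eigencoordinates, and the eigenvalues of $u$ and $u'$ differ by a sign. Put $v(t)=1/l_y$, and choose $v(z)\in(0,1]$ according to the eigenvalue of $z$. After interchanging $u$ and $u'$ if necessary, the values $v(u)=v(\psi)/2$ and $v(u')=v(u)+1/2$ also agree with the eigenvalues. The valuation which is monomial in $t,z,u'$ is therefore integral on invariants, and so $A(v)\ge3$. The volume form is $t^{\nu_i-1}dt\,dz\,du'/u$, whence $A(v)=s_y+v(z)+1/2$. \qed

\subsection{Calculation of $\gamma$}

\subsubsection{A Riemann--Roch formula}

\begin{lemma}\label{rr}
Let $t$ be a function on an isolated Gorenstein threefold singularity $X$, with no other critical point. Take a log resolution which is an isomorphism away from the point. Let $F=\sum N_iF_i$ be the divisor of $t$ on it, and let $\nu_i$ be the log discrepancies. Let ${\rm col}(\theta)$ be the colength in $\omega_X$ of the direct image of $\omega(-\lfloor\theta F\rfloor)$. Then, summing over the exceptional strata,
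\begin{equation}\label{rrf}
24\int_0^1{\rm col}(\theta)\,d\theta=\sum_i(N_i-\nu_i)\chi(F_i^\circ)+\sum_{i<j}\frac{\gcd(N_i,N_j)^2}{N_iN_j}\,\chi(F_{ij}^\circ).
\end{equation}
\end{lemma}

\pf Let $K$ be the relative canonical divisor and $L=K/2-\lfloor\theta F\rfloor$. On a compactification, $\chi(\O)+\chi(\O(K))=2\chi(\O_X)$ by duality. Local vanishing and Riemann--Roch then give
\[
-24\,{\rm col}(\theta)=4L^3-K^2L+2Lc_2 .
\]
Put $P=K+F_{\rm red}$. Since $F\equiv0$, one has $L\equiv P/2+b$ with $b=\sum(\{\theta N_i\}-\frac12)F_i$. The function $b$ is odd under $\theta\mapsto1-\theta$, and
\[
12\int_0^1b^2\,d\theta=\sum_{i,j}\frac{\gcd(N_i,N_j)^2}{N_iN_j}F_iF_j .
\]
Also $c_2=c_2^{\log}-PF_{\rm red}+\sum_{i<j}F_iF_j$, where $c_2^{\log}=c_2(\Omega^1(\log F))$. So the left side of (\ref{rrf}) equals
\[
-P\cdot\Big(c_2^{\log}+\sum_{i<j}\frac{\gcd(N_i,N_j)^2}{N_iN_j}F_iF_j\Big).
\]
Now use $P\equiv\sum(\nu_i-N_i)F_i$, together with $c_2^{\log}F_i=\chi(F_i^\circ)$ and $PF_iF_j=-\chi(F_{ij}^\circ)$. \qed

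\subsubsection{The main theorem}

Fix a minimal model $Y_1$, that is, a model on which $E+D$ is dlt and $Q$ is nef. For an edge of $Y_1$ let $C^\circ$ be the complement of the corners and of $D$. On any model put $\epsilon_i=\int_{E_i^*}(e_y/l_y)\,d\chi$.

\begin{proposition}\label{form}
On $Y_1$,
\[
24\gamma=\alpha+\sum_i(A_i-\alpha)N_i(\epsilon_i+QDE_i)-\sum_i\int_{E_i^*}\frac{l_y\beta(h_y)}{N_i}\,d\chi-\sum_C\frac1{N_1N_2}\int_{C^\circ}m_pg_p^2\,d\chi .
\]
\end{proposition}

\pf Let $h$ be the monodromy of $f$ and $\tilde p_g=\sum_{\alpha_j<1}(1-\alpha_j)$ the spectral genus. The symmetry of the spectrum gives
\begin{equation}\label{sym}
24\gamma=\mu(1-\alpha)+1-\beta(h)-24\tilde p_g .
\end{equation}
The part of the Milnor fibre over $E_i^*\setminus D$ has Euler characteristic $X_i=N_i(\epsilon_i+QDE_i)$. Thus $\mu+1=\sum X_i$, and similarly $\beta(h)=\sum_i\int_{E_i^*\setminus D}(l_y/N_i)\beta(h_y)\,d\chi$.

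Apply Lemma \ref{rr} to $X=\{f=t^M\}$, with $M$ sufficiently divisible. Decomposing into eigenspaces and using (A), the left side is $24M\tilde p_g$. We evaluate the right side over each point of the normalised base change of $Y_1$.

Over $y\in E_i^*\setminus D$ there are $N_i/l_y$ points. At each of them $\{t=0\}$ is smooth or Du Val, so ${\rm col}\equiv0$ for this germ. Lemma \ref{rr}, applied to the germ, shows that it contributes $M(1-A_i)e_y$.

Over a double or triple point $p$ of $E+D$ the germs are toric, and we resolve them torically. Triple points contribute nothing. Over a double point there are $g_p$ germs. Each has two rays on which $t$ has order one, and a third ray $v_3$ on which it has order zero. Only the cones containing $v_3$ contribute. Their terms $1/(N_aN_b)$ telescope to the index of the first two rays modulo $v_3$, which is $Mm_pg_p/(N_1N_2)$. Hence
\[
24\tilde p_g=\sum_i(1-A_i)X_i+\sum\frac1{N_1N_2}\int m_pg_p^2\,d\chi ,
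\]
the last sum being over the open double curves of $E+D$. On $D\cap E_i^*$ one has $g_p=1$, $m_p=l_p$ and $\beta(h_p)=1$. Substitution in (\ref{sym}) gives the result. \qed

The rest of the paper shows that this expression is non-negative.

\begin{theorem}\label{main}
Every isolated singularity $f:(\C^3,0)\to(\C,0)$ has $\gamma\ge0$, that is,
\[
\frac1\mu\sum_{j=1}^\mu\Big(\alpha_j-\frac32\Big)^2\le\frac{\alpha_\mu-\alpha_1}{12}.
\]
\end{theorem}

\section{Reduction to a sum over edges}

\subsection{The sequence of models}

Starting from $Y_1$, run the $(K_Y+E)$-program over $\C^3$ with scaling of $D$. Each step has a {\it level} $r\le1$. The pair $(Y,E+rD)$ is log canonical, and $P_r\equiv\sum(A_i-r)N_iE_i$ is nef and trivial on the extremal ray $R$. By the negativity lemma, either all $A_i<r$ or all $A_i=r=\alpha$.

When the second case is reached, continue with scaling of a general ample divisor until one component of $E$ is left. These steps are given level $\alpha$; the pair $(Y,E+\alpha D)$ stays log canonical. The resulting sequence of models is the {\it main sequence}. On its models $D$ contains no edge or corner.

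For Lemma \ref{mon} only, we put further steps in front. Take a log resolution of $(Y_1,E)$ which is an isomorphism over the normal crossing locus, and run its $(K_Y+E)$-program over $Y_1$. This ends at $Y_1$.

At every step, some combination of all the $E_i$ with coefficients of one sign is trivial on $R$. So the numbers $u_i=E_i\cdot R$ take both signs.

\subsection{The structure of a step}

Write a step as $Y^+\to Z\leftarrow Y^-$, with $R$ on $Y^+$, and with $Y^-=Z$ if the step is divisorial. Let $z\in Z$ be a point whose fibre $F^+$ has positive dimension, and let $F^-$ be the other fibre. Among the components which meet $F^+$, those with $u_i\le0$ contain $F^+$ and those with $u_i\ge0$ contain $F^-$.

Call $z$ {\it simple} if only two components meet $F^+$, say with $u_1<0<u_2$. By the connectedness theorem on $E_1$, a single edge $C$ meets $F^+$, and it does so in a connected set. We say that $z$ is attached to $C$. There are three possibilities.
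\begin{itemize}
\item[(P)] $C\subset F^+$. Then $C^2>0$ on $E_1$, so $E_1$ is contracted to the point $z$.
\item[(L)] $E_1$ is contracted to a curve, and $C$ is a section.
\item[(F)] The step is a flip, and $C$ meets each of $F^\pm$ in one point.
\end{itemize}

\begin{lemma}\label{tor}
Suppose that the step is a flip and that exactly one of the components meeting $F^+$, say $E_0$, has $u_0\ge0$. Then $F^-$ is irreducible and $(E_0,\Diff)$ is toric along it.
\end{lemma}

\pf On $Y^+$ the surface $E_0$ meets $F^+$ in one point $p$. Indeed, if $z$ is not simple then $F^+$ is an edge on which $K_Y+E$ is negative, so it has only one corner. Thus $E_0^-\to E_0^+$ contracts $F^-$ to $p$, and the pair is toric at $p$.

Choose $t_i>0$ so that $K_Y+E-\sum_{i\ne0}t_iE_i$ is trivial on $R$. The induced pairs on $E_0^\pm$ are crepant, and non-toric divisors over $p$ have log discrepancy greater than one. So $F^-$ is a chain of toric curves. Each of them meets every $E_i$ with $u_i<0$, so there is only one. \qed

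Let $z$ be simple. Let $y\in E_2^*\subset Y^-$ be $z$ itself in cases (P) and (L), and the torus-fixed point of $F^-\setminus C\cong\C$ in case (F). In cases (L) and (F), $(E_2,\Diff)$ is toric at $y$.

Let $l_1E_1+l_2E_2={\rm div}\,\varphi$ be the least positive combination which is principal near the fibre. The Milnor fibre of $\varphi$ at $z$ is connected, and has the same homology as its Milnor fibre at $y$. In case (F) this holds because the nearby cycles on $F^-$ are locally constant on $\C^*$ and are the derived direct image across $C$. In particular $l_2=l_y$. Put
\[
e=e_y,\qquad\kappa=l_2\nu_1-l_1\nu_2>0,\qquad\eta=\int_{C\cap F^+}m_p\,d\chi-\int_{C\cap F^-}m_p\,d\chi ,
\]
the last integral being absent in cases (P) and (L). With $j=l_1/l_{y'}$, put
\[
S^+(s)=\int_{F^+\setminus C}j^{-1}S_{y'}(js)\,d\chi(y') .
\]
Let $s'=s+\kappa/(l_1l_2)$. The pairs $(Y^\pm,E-l_1s'E_1-l_2sE_2)$ are crepant, so (B) gives
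\begin{equation}\label{conv}
S_y(s)=\frac s{s'}\,S^+(s')+\Big(1-\frac s{s'}\Big)\frac\eta\kappa,\qquad\mbox{and hence}\quad\frac\eta\kappa=S_y(0)=\beta(\iota_y).
\end{equation}

\begin{lemma}\label{mon}
On every model of the sequence, $\beta(h_y)\le S_y(s)\le S_y(0)$ for all $y\in E_i^*$ and $s\ge0$. At a simple point, $S^+(s)\le\eta/\kappa$.
\end{lemma}

\pf The first claim is trivial on the log resolution. Assume it on $Y^+$. By Lemma \ref{tor} only the points $y$ belonging to simple points need attention on $Y^-$.

The Milnor fibres of $\varphi$ at the Du Val points $y'\in F^+$ embed disjointly in the one at $z$. Their lattices span an $h_y$-invariant root sublattice of $\Lambda_y$, with $j$ copies of $\Lambda_{y'}$ permuted cyclically. By Lemma \ref{weyl} there is a $w$ in its Weyl group with
\[
\beta(wh_y)-\beta(h_y)=S^+(0)-S^+(\infty).
\]
By (\ref{conv}), $S^+(\infty)=\beta(h_y)$. Applying Lemma \ref{weyl} at $y$ gives
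\[
\beta(h_y)\le S^+(s)\le S^+(0)=\beta(wh_y)\le S_y(0),
\]
and (\ref{conv}) completes the induction. \qed

\begin{lemma}\label{ns}
If $z$ is not simple, the sets $F^\pm\cap E_i^*$ contribute zero to $\epsilon_i$ and to $\int_{E_i^*}l_yS_y(s_y)\,d\chi$.
\end{lemma}

\pf For $F^-$ this follows from Lemma \ref{tor}, as the set is empty or an orbit $\C^*$. Suppose that $F^+$ meets $E_1^*$. Then at least two other components have $u_i>0$, and both contain $F^-$. The Milnor fibre of a principal positive combination of the $E_i$ has Euler characteristic zero, as one sees on $Y^-$. This gives the first claim.

For the second, compare the stringy Euler numbers of $(Y^\pm,E-\sum t_iE_i)$ over $z$. They are equal as rational functions on the hyperplane $\sum t_iu_i=\sum\nu_iu_i$. Fix $t_1=\nu_1$ and let the other $t_i$ tend to infinity. Every term except that of $F^+\cap E_1^*$ tends to zero. \qed

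At a simple point of the main sequence put $\delta=l_2N_1-l_1N_2$. Then
\begin{equation}\label{rA}
r=\kappa/\delta,\qquad r-A_i=\frac{l_i\Delta}{\delta N_i}\quad(i=1,2).
\end{equation}
So $A_1\ge A_2$, in agreement with the earlier numbering, and equality holds only at level $\alpha$. If $p\in C\cap F^+$ is not on $D$, then $(l_1,l_2)$ and $(N_1,N_2)/g_p$ both lie in the lattice, of index $m_p$, of combinations which are Cartier at $p$. Hence, with $L=\delta/g$,
\begin{equation}\label{div}
m_pg_p\,|\,\delta,\qquad n_p\,|\,L .
\end{equation}

\subsection{The history of an edge}

Now read the main sequence backwards, so that the level increases. Discrepancies change strictly over the exceptional locus of a step, so edges and corners are never destroyed. An edge $C$ is born at some level $r_0$; let $d=D\cdot C$ at that moment. Its birth is of type (P), of type (L), or of the remaining type
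\begin{itemize}
\item[(N)] $C$ is contracted by the step and has a corner.
\end{itemize}
In type (N) one has $(K_Y+E)C<0$, so there is one corner and at most one orbifold point. In type (L) a general point has $\kappa=\eta=1$, so $k=1/r_0$ is an integer divisible by $g$.

After birth, a point $p\in C$ can change only while it lies on $D$. Its coefficient in (\ref{adj}) is the same on both sides of a step. If the step is not simple there, then $p$ becomes a corner, by connectedness, and the level is $1/a_p$. Otherwise the step is of type (F), $m_p$ increases by $\eta$, and $a_p$ does not increase. An orbifold point of $C\subset Y_1$ is {\it old} if it was never on $D$, and {\it late} if it left $D$ in a flip.

Let $\pi(r)=P_r\cdot C$, computed on a model of the sequence on which $P_r$ is nef, and let $\pi=0$ below $r_0$. On $[r_0,1]$ this function is non-negative, non-decreasing and concave. Put $\pi_0=\pi(r_0)$, which vanishes except in type (L), and $\omega=\pi(1)$. Thus $-\omega$ is the orbifold Euler characteristic of $C^\circ$.

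For $\Delta>0$ put
\[
w(r)=\frac{\Delta^2}{r-A_1},\qquad I=\int\frac{\Delta^2(1-A_1)}{(r-A_1)^2}\,d\pi(r),
\]
where the atom at $r_0$ is included. For $\Delta=0$ put $w=I=0$. Define
\[
T(C)=I+\int\Big(\frac{e\,w(r)}\delta+\frac\eta r\Big)d\chi(z)-\int_{C^\circ}m_pg_p^2\,d\chi ,
\]
the middle integral being over all simple points attached to $C$ in the main sequence.

\begin{proposition}\label{loc}
$\displaystyle24\gamma\ge\sum_C\frac{T(C)}{N_1N_2}$.
\end{proposition}

\pf On each model consider
\[
\Phi=\alpha+\sum_i(A_i-\alpha)N_i(\epsilon_i+QDE_i)-\sum_i\int_{E_i^*}\frac{l_yS_y(s_y)}{N_i}\,d\chi .
\]
On the model with one component $A_i=\alpha$, and the last sum is $\alpha$ times the stringy Euler number of the smooth point $0$. So $\Phi=0$ there. By Proposition \ref{form} and Lemma \ref{mon} it suffices to bound $\Phi(Y_1)$ below. We write $[\,\cdot\,]$ for the change from $Y^-$ to $Y^+$. For $\Delta>0$ put $W(r)=w(r)(r-\alpha)/(r-A_2)$, and put $W=0$ otherwise.

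By Lemma \ref{ns}, only simple points change the last sum and the $\epsilon_i$. The last sum changes by $l_1S^+(s')/N_1-l_2S_y(s)/N_2$, where $s=\nu_2/l_2$ and $s'=\nu_1/l_1$. After substituting (\ref{conv}), the coefficient of $S^+(s')$ is $(A_1-A_2)/s'\ge0$. By Lemma \ref{mon} the change is at most $-\eta/(rN_1N_2)$. In case (L) equality holds for almost all $z$, so this bound may be integrated.

The Milnor fibre at $z$ has Euler characteristic $e$, so $[\epsilon_1]=e/l_1$ and $[\epsilon_2]=-e/l_2$. By (\ref{rA}) this adds $eW(r)/(\delta N_1N_2)$ to $\Phi$.

For the intersection numbers we may assume $r>\alpha$. From (\ref{lin}),
\[
(r-A_i)\,QDE_i=QP_rE_i+\sum_j(A_i-A_j)N_j\,QE_iE_j .
\]
Therefore
\[
\Big[\sum_i(A_i-\alpha)N_i\,QDE_i\Big]=\sum_C\frac{W(r)\,[Q\cdot C]}{N_1N_2}+\sum_i\frac{(A_i-\alpha)N_i}{r-A_i}\,[QP_rE_i].
\]
As $P_r$ comes from $Z$, the last sum vanishes unless a divisor is contracted to a curve. In that case the only non-zero terms are $[QP_rE_1]=\pi_0(\delta-\kappa)/l_1$ and $[QP_rE_2]=-\pi_0(\delta-\kappa)/l_2$, taken at a general $z$. Their contribution is
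\[
\pi_0(1-r)\Delta\left(\frac{A_1-\alpha}{(r-A_1)^2}-\frac{A_2-\alpha}{(r-A_2)^2}\right)\ge\frac{\pi_0(1-r)\,|w'(r)|}{N_1N_2}.
\]

Between steps $Q\cdot C=\pi+(1-r)\pi'$. Summation by parts gives
\begin{equation}\label{abel}
\sum_{\rm steps}W(r)[Q\cdot C]=W(r_0)\pi_0+\int_{r_0}^1\big(W-(1-r)W'\big)\pi'\,dr .
\end{equation}
Now $W\ge w$, $-W'\ge-w'$, and $w-(1-r)w'$ is the integrand of $I$. So $W$ may be replaced by $w$ throughout. In case (L) this requires $\pi_0+\int(e/\delta)\,d\chi\ge0$, which follows from (\ref{Lint}) below. \qed

In case (L) a simple point with $m_p=m$ has $\eta=m$ and $\delta=km/e$, by (\ref{conv}). At birth, the complement of the corners in $C$ has orbifold Euler characteristic at least $-\pi_0$. Hence, over the simple points of this step,
\begin{equation}\label{Lint}
\int\frac e\delta\,d\chi\ge-\frac{\pi_0}k,\qquad\int\frac\eta r\,d\chi\ge-k\pi_0+k\sum_p\Big(m_p-\frac1{m_p}\Big).
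\end{equation}

\section{The contribution of an edge}

\subsection{Gains and losses}

Define the {\it loss} at an orbifold point to be $\ell_p=(n_p^2-1)/m_p$. Then
\[
-\int_{C^\circ}m_pg_p^2\,d\chi=g^2\Big(\omega-\sum\ell_p\Big).
\]
If $\Delta=0$ there are no losses and $T(C)\ge0$. In type (L) this uses (\ref{Lint}) and $g=k$, which holds because $A_1=A_2=1/k$.

Assume from now on that $\Delta>0$, and put
\[
x(r)=\frac{\sigma}{r-A_1},\qquad x=x(r_0).
\]
Both $x(r)$ and $x(r)-\sigma/r$ are positive and decreasing. At a simple point, (\ref{rA}) gives
\begin{equation}\label{x1}
x(r)\ge\frac\sigma{r-A_2}=\frac{\sigma+Ls_y}r .
\end{equation}
If $y$ is toric then $\eta=e\kappa$, and Lemma \ref{sb} gives
\begin{equation}\label{x2}
\frac\sigma{r-A_2}\ge\frac\sigma r+\frac{L\delta}\eta\ge\frac{(e+L)\delta}\eta .
\end{equation}

A simple point of type (P) or (F) has a {\it gain} $o=\sigma e\,x(r)/\delta$ and a {\it credit} $\eta/(rg^2)$. An old point on an edge of type (L) has the credit $k(m_p-1/m_p)/g^2$. By (\ref{Lint}),
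\begin{equation}\label{TJ}
T/g^2\ge{\cal J}+\omega+\sum{\rm gains}+\sum{\rm credits}-\sum\ell_p ,
\end{equation}
where $g^2{\cal J}=I-(w(r_0)/k+k)\pi_0$ in type (L), and $g^2{\cal J}=I$ otherwise.

In type (P) write $(E_2,\Diff)$ at $y$ as $\C^2/\hat\Gamma$. The Du Val point in the chart is $\C^2/\Gamma$, with $\hat\Gamma/\Gamma$ cyclic. The curve $C$ comes from an invariant plt blow-up of $\C^2$, which is a weighted blow-up \cite{Pr}. There are two cases.
\begin{itemize}
\item $\hat\Gamma$ is diagonal. Then $y$ is toric, and $C$ is born with two distinguished points, of orders $m,m'\ge1$, and no other orbifold points. We call this birth {\it toric}. Here $\eta=m+m'$, and $e\delta=\eta/r_0=dmm'$ by (\ref{adj}).
\item The blow-up is the ordinary one and $C$ is the quotient of ${\mathbb P}^1$ by a non-cyclic group. We call this birth {\it platonic}.
\end{itemize}

\begin{lemma}\label{plat}
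The gain $o$ of a platonic birth is at least the sum of the losses at the old points.
\end{lemma}

\pf By (\ref{x1}), $o\ge e(1+Ls_y)/\kappa$. Each loss is at most $n_p-1/n_p$, and $n_p\,|\,L$, so we may assume $L\ge2$. The number $\eta$ is the sum of the three orders minus one, and it exceeds the total loss. If $\Gamma$ and $\hat\Gamma$ have the same image in ${\rm PGL}_2$, then $\kappa=1$ and $e=\eta$, and we are done. The other cases are as follows, by (\ref{conv}) and Lemma \ref{sb}.
\[
\begin{array}{llcl}
\mbox{orders}&\Lambda_y&\kappa&\mbox{lower bound for }o\\ \hline
(2,2,m)&A_{2m-1}&2&2+3L\\
(2,2,m),\ m\ge4\mbox{ even}&D_{m/2+2}&2&5/2+5L/4\\
(2,2,m),\ m\mbox{ odd}&A_{m-1}&4&3/4+9L/8\\
(2,3,4)&E_6&2&7/2+7L/4\\
(2,3,3)&D_4&3&5/3+5L/6
\end{array}
\]
In the first two rows the loss is at most $3+L$. In the third it is at most $L$ for odd $L$, and at most $3+L/2-2/L$ for even $L$. In the fourth it is at most $3$ for $L=2$, and always less than $8$. In the last row it is at most $3/2$ for $L=2$, and at most $25/6$ unless both points of order three are old with $n_p=3$. In that event $d/g=-B\cdot C\in\frac12\Z$, so $L=18d/g\ge9$, while the loss is less than $7$. \qed

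For a late point put $b=\delta/m_p$, taken at its last flip. By (\ref{div}), $g_p\,|\,b$. The level of that flip is less than $1/b$, and $a_p=eb$ just before it.

Call a point {\it slow} if it lies on $D$ in $Y_1$, or became a corner when $a_p=1$, or is late with $b=1$. Slow points have $g_p=1$, and a point which ever has $a_p=1$ is slow. Corners and slow points are called {\it ends}. Ends are no longer counted as orbifold points.

An orbifold point is {\it settled} in each of the following cases:
\begin{itemize}
\item $n_p=1$, so that there is no loss;
\item it is old and the birth is platonic, so that Lemma \ref{plat} applies;
\item $g_p=1$ and it is not an old point in type (N). Its loss is then covered by its credit (for a toric birth, by the share $m_p/(r_0g^2)$).
\end{itemize}
The other orbifold points are {\it open}.

\begin{lemma}\label{xb}
Let $p$ be an orbifold point, and write $m=m_p$, $n=n_p$.
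\begin{itemize}
\item[(i)] If $p$ is late, its last flip has $x(r)\ge2(n+1)m/(m-1)$ and $o\ge(n+1)/(m-1)$.
\item[(ii)] If $p$ is old in type (L), then $x\ge g_p(n+1)$, and its loss minus its credit is at most $\frac x4(1-\frac1m)$.
\item[(iii)] If $p$ is old in type (N), then $d\ge1$ and $x\ge dm$.
\item[(iv)] If $p$ is old and the birth is toric, then $d\ge c$ and $x\ge(ng_pm+dmm')/(m+m')$.
\end{itemize}
Hence every open point has $x\ge n$. It has $x\ge2n$ unless $d<2$ in (iii) or (iv), and then there is a slow point.
\end{lemma}

\pf The bounds for $x$ and $o$ in (i), (ii) and (iv) follow from (\ref{div}) and (\ref{x2}). In (ii), $k\ge g_p$ shows that loss minus credit is at most $(1-1/g_p)(n^2-1)/m$; now use $(g_p-1)/g_p^2\le1/4$. In (iii), $x\ge1/r_0=dm$. In (iii) and (iv) the divisor (\ref{adj}) has degree zero at birth and coefficients at most one. So $D$ passes through a point of order one, and its multiplicity there is divisible by $c$. \qed

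\subsection{Two bounds for ${\cal J}$}

In type (L), (\ref{x2}) at a general point gives $x\ge\sigma k+k^2/g$. Suppose first that $g=1$. Then all points are settled, and $I+\omega\ge(w(r_0)/k+k)\pi_0$, because $I\ge w(r_0)\pi_0$ and either $k=1$ or $w(r_0)\ge3k$. So $T\ge0$.

In type (L) we therefore assume $k\ge g\ge2$. Put $\Xi_0=(1-1/k)x-\sigma/k-1/8$. The part of ${\cal J}$ proportional to $\pi_0$ is at least $(\sigma+\Xi_0)x\pi_0$, and
\begin{equation}\label{xi0}
\Xi_0\ge\frac38+\frac{x-\sigma k}2>1,\qquad\Xi_0\ge\frac x4-\frac18,\qquad g^2{\cal J}\ge\frac23I .
\end{equation}
If there is an open point, then $x-\sigma k\ge4$ by (\ref{x2}), and so $\Xi_0\ge19/8$.

Let $\omega^\sharp$ be $\omega$ plus the sum of $1/m_p$ over the slow late points. Put
\[
F(X)=(X+1)\omega^\sharp+\sum{\rm gains}+\sum{\rm credits}-\sum\ell_p ,
\]
omitting the terms of the slow late points. The first bound is
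\begin{equation}\label{J1}
T/g^2\ge F(\sigma x).
\end{equation}
Indeed $Q\cdot C$ never increases after birth. So (\ref{abel}), with $w$ in place of $W$, gives
\[
{\cal J}\ge\sigma x\omega+\sigma\sum(x-x(r))\,\big|[Q\cdot C]\big|,
\]
summed over the later steps. The last flip at a slow late point lowers $Q\cdot C$ by at least $1/m$. Its gain is at least $\sigma x(r)/m$ and its credit at least $\ell_p+1/m$. Now (\ref{J1}) follows from (\ref{TJ}).

The second bound applies if there is no slow point. Let $r_1$ be the last level at which a point leaves $D$, or $r_1=r_0$ if $d=0$. Then $r_1\le1/2$, and $\pi$ is constant beyond $r_1$. The mean of $(r-A_1)^{-2}$ on $[r_0,r_1]$ is $(r_0-A_1)^{-1}(r_1-A_1)^{-1}$. As $\pi$ is concave, it follows that
\begin{equation}\label{J2}
T/g^2\ge F\big((1+\Xi)x\big),\qquad\Xi=(1-r_1)\,x(r_1)\ge1 .
\end{equation}
In type (L), $\Xi$ is to be replaced by the smaller of this number and $\Xi_0$.

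\subsection{The estimate}

Let $q$ be a corner created at level $1/k_q$, with $k_q\ge g_q\ge2$. A {\it charge} at $q$, of {\it height} $A<1/k_q$, is a number $\tau_q=3\lambda(g_q-1)$, where $0<\lambda\le1$ and
\begin{equation}\label{ch}
\frac1{1/k_q-A}\ge k_q+2\lambda g_q .
\end{equation}

\begin{proposition}\label{edge}
Let $C$ be an edge with $\Delta>0$.
\begin{itemize}
\item If $\omega>0$, and some (possibly none) of its corners carry one charge each, of height $A_1$, then $T/\Delta\ge\sum\tau_q$.
\item If $\omega=0$ and $T<0$, then $C$ has a single end, which is a corner $q$, and there is a charge at $q$ of height $A_2$ with $T/\Delta\ge-\tau_q$.
\end{itemize}
\end{proposition}

\pf On the scale of $T/g^2$ a charge costs $\sigma\tau_q/g$. By (\ref{ch}), $x\ge\sigma g_q(1+2\lambda)$. Hence
\begin{equation}\label{cost}
\tau_q\le x(g_q-1),\qquad\sigma\tau_q\le\tfrac14\phi\,g_qx,\qquad\mbox{where }\phi=\frac{3\lambda}{1+2\lambda}\le1 .
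\end{equation}
Let $\Sigma$ be a component of $\tilde C$ with the points over the ends removed, and put $\tilde\omega=g\omega^\sharp/c$. The Riemann--Hurwitz formula reads
\begin{equation}\label{RH}
g\omega^\sharp=-c\chi(\Sigma)+\sum g_p(1-1/n_p),\qquad\mbox{while}\quad g\ell_p=g_p(n_p-1/n_p).
\end{equation}

\medskip\noindent{\it Case 1: $\chi(\Sigma)\le0$.} Open points have $x\ge n_p$, so (\ref{RH}) gives $gF(X)\ge-Xc\chi(\Sigma)$ for $X\ge x$. This proves the claim if there are no charges. If there is a slow point, then $-c\chi(\Sigma)\ge\sum(g_q-1)$, summed over the charged corners, and (\ref{J1}) and (\ref{cost}) suffice. If there is none, then $\tilde\omega>0$ is at least a quarter of the number of punctures of $\Sigma$. So the charges cost at most $x\omega$, and (\ref{J2}) suffices.

\medskip\noindent{\it Case 2: $\Sigma\cong\C$.} There is one end $q$, with $g_q=c$. Since $\omega^\sharp\ge0$ there are $j\ge2$ orbifold points.

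Suppose that $q$ is charged. Then there is no slow point and $\tilde\omega\ge1/6$, so the charge costs at most $\frac32\phi x\omega$. If $r_1$ is the level of the last flip of a late point, then $(1-r_1)x(r_1)\ge2$. Otherwise $r_1$ is the level of $q$, and
\begin{equation}\label{lastq}
(1-r_1)x(r_1)\ge\sigma(c-1)(1+2\lambda).
\end{equation}
In type (L) there is an open point, so $\Xi_0\ge19/8$. Thus always $\Xi\ge\frac32\phi$. So, with or without a charge, it is enough to show that $F(x)\ge0$.

Put $U=x+1$. Then $F(x)\ge\sum t_p-U$, where $t_p$ is $U(1-1/m_p)-\ell_p$ together with the gain and credit assigned to $p$. Lemma \ref{xb} gives
\[
\begin{array}{ll}
t_p\ge U/2+3/2&\mbox{if $p$ is late,}\\
t_p\ge U/2&\mbox{if $p$ is settled,}\\
t_p\ge U/2-3/2&\mbox{if $x\ge2n_p$,}\\
t_p\ge3U/8&\mbox{if $p$ is old in type (L).}
\end{array}
\]
There is at most one old point in type (N), and there are at most two after a toric birth. An open point with $x\ge2n_p$ forces $U\ge5$. Consequently $F(x)\ge0$, except possibly when an open point has $x<2n_p$, or when $j=2$, both points are old and one is open.

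In the first situation there is a slow point, so the birth is not of type (N). It is therefore toric, with $d<2$ and $c=1$. The only other orbifold point is the second distinguished point, and Lemma \ref{xb}(iv) forces $n_p=m_p$. In the second situation the birth is toric or of type (L). The cover $\Sigma\to C$ is branched over at most one orbifold point.

So in both situations there are just two orbifold points $p,p'$, and we may assume $n_p=m_p=m$. For a toric birth put $v=dm'/g$. It is a positive integer, because $B$ is Cartier at $p$. Then $eL=mv$, the credit of the birth is $mv/g$, and $o\ge(mv+e^2)/\eta$.

\smallskip
{\it (a) Toric birth, $c=1$.} Here $g\ge2$ and $g_{p'}=1$, so the final order $m''$ of $p'$ is at least $\max(g,m')$. Also $x\ge m(gm+m')/\eta$. Set aside the credit $m''/g^2$ for $p'$; at least $(m-1)/g$ is left. Therefore
\begin{align*}
\eta F(x)&\ge(gm+m')\Big(m-1-\frac m{m''}\Big)-(m-1)\eta+m+1+\frac{(m-1)\eta}g\\
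&\ge(m-1)\Big((g-2)m-1+\frac\eta g\Big)\ge0 .
\end{align*}

In the remaining cases both points are old, and $\omega^\sharp=1-1/m-1/m'$ with $m'=m_{p'}$.

\smallskip
{\it (b) Type (L), $\omega^\sharp>0$.} If $c=1$, then $p'$ is settled and $\frac14(1-\frac1m)\le\omega^\sharp$, so $F(x)\ge0$. Let $c\ge2$. By Lemma \ref{xb}(ii) the net loss is at most $\frac x4(1+\omega)\le\frac74x\omega$. Inequality (\ref{lastq}) holds, with $\lambda=0$ if there is no charge. Together with $\Xi_0\ge19/8$ it gives $1+\Xi-\frac32\phi\ge\frac74$. Now use (\ref{J2}).

\smallskip
{\it (c) Toric birth, $c\ge2$, $\omega>0$.} Put $n'=n_{p'}$ and $M=\max(m,n')$. Then $x\ge cM$ and $M\tilde\omega\ge1/2$, so $xg\omega\ge2$. Hence the term with $\lambda$ in (\ref{lastq}) pays the charge, and it suffices to show that
\[
F(cx)\ge c^2M\omega+1+\frac{mv+1}\eta+\frac{mv}g-m-\frac{n'^2}{m'}
\]
is non-negative.

If $n'=m'$, then $g=c$, $mv\ge mm'\ge\eta$, $M\ge3$ and $M\omega\ge M/2-1$. The right side is at least $M-2$ for $c=2$, and at least $5M/2-7$ for $c\ge3$. If $n'=1$, it is at least $3m-3-(4m+1)/m'+(m+1)/\eta$. This is positive for $m'\ge3$, and also for $m'=2$, since then $m\ge3$. If $2\le n'\le m'/2$, use $2M\omega\ge n'/2$ and $2m\omega+1\ge m$.

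\smallskip
{\it (d) $m=m'=2$.} If $c\ge2$ then $\omega=0$; if $c=1$ there is no charge. Here $g$ is $c$ or $2c$, and in both cases $\sum\ell_p=3c/g$. The gain and credits add up to at least $3/g$. In type (L) they are $3k/g^2$, and for a toric birth they are at least $\frac34+4c/g^2$. So
\[
T/\Delta\ge-3(c-1)/\sigma .
\]
Let $c\ge2$. Then $q$ is a corner of level $r_0\le1/c$. By (\ref{x2}), the choice $\lambda=1/\sigma$ satisfies (\ref{ch}) at height $A_2$ provided that $L\delta/\eta\ge2c$. This fails only for a toric birth with $L=2$ and $g=c$. Then $eL=mv\ge4$, so $e\ge2$ and $o\ge2$. Hence $T/\Delta\ge-(c-4)/\sigma$, and $\lambda=1/(2\sigma)$ serves.

\medskip\noindent{\it Case 3: $\Sigma\cong{\mathbb P}^1$.} There are no ends, hence no charges. On $Y_1$ one has $D\cdot C=0$. Also $\omega>0$, since otherwise (\ref{lin}) and $\Delta\ne0$ would make $C$ numerically trivial. Let $S$ be the sum and $M$ the maximum of the orders of the points of $\Sigma$ over open points.

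Suppose first that $S\le36$. We apply (C) to $E_2$. Let a function on $\C^3$ have order $j$ along $E_2$, with leading coefficient of order $i$ along $C$. Its initial term is a section of $\O(-iE_1-jE_2)|_C$ on every model containing $C$. Write $(i,j)=a(N_1,N_2)-t(\nu_1,\nu_2)$. The degree of this bundle on $Y_1$ is $t\omega$, so $t\ge0$. The contraction of $E_1$ at birth gives $l_2i\ge l_1j$, that is, $a\ge r_0t$. For $a=rt$ the degree on a suitable model is $t\pi(r)$, where $\pi=\omega$ for $r\ge1$. Count sections with $j<\lambda$, using $j=tN_2(r-A_2)$ and $di\,dj=\Delta\,t\,dt\,dr$. As $\lambda\to\infty$, (C) gives
\[
\frac{27}{A_2^3}\le2\Delta\int_{r_0}^\infty\frac{\pi(r)\,dr}{(r-A_2)^3}=\Delta\int\frac{d\pi}{(r-A_2)^2}.
\]
Now $(1-A)/(r-A)^2$ increases with $A$, and $A_2<r_0\le1/\max(2,c)$. Hence
\[
I/\Delta\ge27(1-A_2)/A_2^3\ge54c .
\]
So $g{\cal J}\ge36c$, by (\ref{xi0}) in type (L). The open losses add up to at most $cS/g$, and $T\ge0$ by (\ref{TJ}).

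Now let $S\ge37$. Here $x\ge2M$ and $\Xi\ge2$, so by (\ref{J2}) it suffices that $6M\tilde\omega\ge S$. Give a point of $\Sigma$ of order $n\ge2$ the weight $6M(1-1/n)$, less $n$ if it lies over an open point. We need total weight $12M$. For $n\ge2,3,4,5$ the weight is at least
\[
3M-2,\qquad4M-3,\qquad\tfrac92M-4,\qquad\tfrac{24}5M-5
\]
respectively, and one point has order $M$ and weight $5M-5$. Six points always suffice. Four or five suffice, since then $M\ge8$.

With three points, consider the other two orders. If both are at least $3$, then $M\ge13$. If they are $2$ and $4$, then $M\ge31$. If they are $2$ and at least $5$, then $M\ge18$. In each case the total weight is at least $12M$. As $\tilde\omega>0$, only $(2,3,M)$ with $M\ge32$ remains. The three orders are distinct, so $\Sigma\to C$ has degree one and $n_p=m_p$ everywhere. Lemma \ref{xb}(i) and (\ref{xi0}) then give $\Xi\ge6$, and $14M\tilde\omega\ge M+5\ge S$. \qed

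\subsection{Proof of the main theorem}

Let $\xi$ be a real number different from all the $A_i$. Say that an edge of $Y_1$ {\it crosses} $\xi$ if $A_2<\xi<A_1$. Since $A_1-A_2=\Delta/(N_1N_2)$, Proposition \ref{loc} gives
\[
24\gamma\ge\int\sum_{C\ {\rm crosses}\ \xi}\frac{T(C)}\Delta\,d\xi .
\]
We show that the integrand is non-negative.

A corner of a crossing edge lies on exactly one other crossing edge. Start from a crossing edge with $T<0$. It has a corner $q$ with a charge $\tau_q$ as in Proposition \ref{edge}. Pass through $q$ to the next crossing edge.

Suppose that this edge has $\omega=0$. By (\ref{adj}), either $q$ is the only point missing from $C^\circ$, or $C^\circ\cong\C^*$ has no orbifold points. In the second case $\tilde C$ is equally branched over the two missing points, so the other one is a corner with the same $g_q$. It has the same level as $q$, because $\pi\equiv0$. Continue through that corner.

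This path cannot stop at an edge with $\omega=0$. If it did, all its edges would have $Q\cdot C=D\cdot C=0$. By (\ref{lin}), for any numbers $h_i$ and any edge $C\subset E_1\cap E_2$ of the path,
\[
\Delta\;C\cdot\sum h_iE_i=\sum_{{\rm corners}\ C\cap E_3}\det\begin{pmatrix}h_1&h_2&h_3\\ \nu_1&\nu_2&\nu_3\\ N_1&N_2&N_3\end{pmatrix}.
\]
Each corner occurs for two edges, with opposite signs. So the effective cycle $\sum\Delta\,C$ would be numerically trivial, contradicting projectivity.

The path therefore reaches an edge $C'$ with $\omega>0$, through a corner with the same $g_q$ and the same level as $q$. The height of the charge is less than $\xi$, and $A_1(C')>\xi$. The left side of (\ref{ch}) increases with the height, so $\tau_q$ is also a charge of height $A_1(C')$ at this corner. The path can be retraced from $C'$ and the corner, so no corner of $C'$ is charged twice. By Proposition \ref{edge} the terms $T(C')/\Delta$ cover all the negative terms. This proves Theorem \ref{main}. $\square$

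\section{Comments}

Together with \cite{Br} and \cite{BKL1}, Theorem \ref{main} shows that Hertling's inequality holds for all isolated singularities in $n$ variables if and only if $n\le3$. The ratio $\gamma/\mu$ is additive under Thom--Sebastiani sums \cite[Lemma 7.3]{H}. So the inequality also holds, in any dimension, for singularities of corank at most three and for their sums.

Proposition \ref{loc} is a three-variable counterpart of Br\'elivet's expression of the defect as a sum over the edges of an Eisenbud--Neumann diagram. It can be checked against known values. A superisolated singularity whose tangent cone is a quartic with one ordinary cusp has a single edge, with $(N_1,\nu_1)=(30,23)$, $(N_2,\nu_2)=(4,3)$ and $r_0=5/6$. One finds $T=10+10+6-10=16$. So the bound is $2/15$, which is exactly the value of $24\gamma$ given by \cite[(2.5)]{BKL2}.

The argument does not determine the singularities with $\gamma=0$. It would be interesting to know whether, in three variables, they are precisely the semi-weighted-homogeneous ones.

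\end{document}
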